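\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfq}{\mathfrak{q}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nm}{\mathbf{N}}
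\newcommand{\e}{\mathbf{e}}
\newcommand{\hh}{\hat h}
\newcommand{\Gt}{\widetilde G}
\newcommand{\Yt}{\widetilde Y}
\newcommand{\Ot}{\widetilde O}
\newcommand{\nn}[1]{\|#1\|_{+}}

\begin{document}

\title{Points over a fixed number field on Shimura curves of large level or large discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be any number field. We determine the $k$-rational points on all
Shimura curves of $\Gamma_0(p)$-type, for $p$ outside a finite set which
depends on $k$ alone: they are the evident CM points. We also show that only
finitely many Shimura curves $M^B$ have a non-CM point over $k$.
The theorems of Jordan, Arai--Momose and Arai on these questions exclude the
fields which contain the Hilbert class field of an imaginary quadratic field.
We reach these fields by combining an equivariant inequality of Vojta type with
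the theorems of Gross--Zagier and Kolyvagin.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $B$ be an indefinite quaternion division algebra over $\Q$, with
discriminant $d$ and maximal order $\cO$. A QM-abelian surface is an abelian
surface $A$ with an action $i$ of $\cO$. The coarse moduli space of these pairs
is the Shimura curve $M^B$ over $\Q$. For a prime $p\nmid d$, adding an
$\cO$-submodule $V\subset A[p]$ of order $p^2$ gives the curve $M_0^B(p)$.
A point is a CM point if $\End_\cO(A)\ne\Z$; this ring is then an imaginary
quadratic order. The work of Mazur \cite{Ma} and Momose \cite{Mo} on $X_0(p)$
has the following counterparts.

\begin{thm}\label{known}
(1) {\rm\cite[Theorem 1.3]{AM}} Let $k$ be a quadratic field other than an
imaginary one of class number one. For all large $p$, the set $M_0^B(p)(k)$
contains only elliptic points, and it is empty if $k$ splits $B$.

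(2) {\rm\cite[Theorem 1.1]{A}} Let $k/\Q$ be a finite Galois extension containing no
Hilbert class field of an imaginary quadratic field. Suppose that some prime $q$
is unramified of odd residue degree in $k$ and that $\Q(\sqrt{-q})$ does not
split $B$. Then $M_0^B(p)(k)=\emptyset$ for all large $p$.

(3) {\rm\cite[Theorem 6.6]{J}} Let $k$ be imaginary quadratic of class number
at least two. Only finitely many $B$ split by $k$ have $M^B(k)\neq\emptyset$.
\end{thm}

A field which contains a Hilbert class field carries CM points for infinitely
many $p$ and $B$. The proofs of Theorem \ref{known} use isogeny characters,
and these do not distinguish a CM point from a non-CM one.
Our main result has no hypothesis on $k$ or $B$.

\begin{thm}\label{main}
For every number field $k$ there is a finite set $\cN(k)$ of primes,
independent of $B$, with the following property. If $p\notin\cN(k)$ and
$p\nmid d$, then $M_0^B(p)(k)$ consists exactly of the CM points $(A,i,A[\mfp])$
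such that $k$ contains the ring class field of $\End_\cO(A)$ and $\mfp$ is a
prime of $\End_\cO(A)$ of norm $p$.
In particular $M_0^B(p)(k)=\emptyset$ if $k$ contains no Hilbert class field of
an imaginary quadratic field.
\end{thm}

The independence of $B$ comes from a second theorem, proved by the same argument.

\begin{thm}\label{disc}
For every number field $k$, only finitely many $B$ have a non-CM point in $M^B(k)$.
\end{thm}

\begin{rmk}\label{inputs}
One input is at present a preprint: Liu's zero-free half-plane
(Theorem \ref{liu}). It is used once, to exclude characters of type 2 in
Proposition \ref{char}. For abelian $k$ the result of \cite{OA} on Dirichlet
$L$-functions suffices. For quadratic $k$ and a fixed $B$, one can quote
\cite[Theorem 5.9 and Proposition 5.10]{AM} instead, so Theorem \ref{main} then
rests on published results only. We do not prove that the bounds depend only on
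$[k:\Q]$.
\end{rmk}

In Sections \ref{sec:char} and \ref{sec:cover} we show that a non-CM point $y$
and a CM point $z$ lift to essentially the same twist of a large abelian
covering. Sections \ref{sec:heights} and \ref{sec:hecke} study heights and
Hecke curves on this covering. In Sections \ref{sec:vojta} and \ref{sec:orth}
we prove that $y$ is almost orthogonal to the Hecke module of $z$.
This is contradicted in Section \ref{sec:heegner}: by Kolyvagin's rank one
theorem if $y$ has large height, and by the reductions of $y$ otherwise.
Section \ref{sec:cons} records consequences.

The height inequalities follow the methods of Mumford \cite{Mu} and Vojta
\cite{V}. Letting a group action turn a point of small height into an anchor is
the idea of Bombieri's equivariant Thue--Siegel principle \cite{Bo}.
For other uses of heights, rank one quotients or automorphisms in related
problems see \cite{P}, \cite{DL} and \cite{GP}.

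\vspace{3mm}
\noindent{\bf Notation}

Isogenies are $\cO$-linear, and the norm of an isogeny is the square root of its
degree. An isogeny is primitive if no integer $>1$ divides it.
We write $H_L$ for the Hilbert class field of $L$, and $\Nm\mfa$ for the norm of an ideal.
Heights and arithmetic intersection numbers are divided by the degree of the
base field. From Section \ref{sec:cover} on, $N$ is a large squarefree integer
with $\omega(N)$ prime factors. Then $a\lesssim b$ means $a\le N^{o(1)}b$, and
$\Ot(b)$ is a quantity of absolute value $\lesssim b$. Implied constants and
rates depend only on $k$. Note that $C^{\omega(N)}\lesssim1$ for fixed $C$.

\section{Classification of characters}\label{sec:char}

Assume that $k$ is Galois over $\Q$. Let $X$ be $M^B$ or $M_0^B(p)$, and let
$x\in X(k)$ be a non-CM point, represented by $A$ over $\Qb$.
For $l\mid d$ let $V_l\subset A$ be the kernel of the two-sided prime ideal of
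$\cO$ above $l$; it is a line over $\F_{l^2}$ (cf.\ \cite{J}).
If $X=M_0^B(p)$, put also $V_p=V$. Since $\mathrm{Aut}_\cO(A)=\{\pm1\}$, each
$V_l$ gives a character
$\lambda_l:\Gal(\Qb/k)\to\overline{\F}_l^{\times}/\{\pm1\}$.

The surface $A$ has good reduction at every place of $\Qb$. Let $q$ split
completely in $k$, and let $\sigma$ be a Frobenius element at a place above
$\mfq\mid q$. The relative Frobenius followed by an isomorphism
${}^\sigma\!A\cong A$ is an endomorphism $\beta_\mfq$ of the reduction.
It has norm $q$ and integral trace of absolute value at most $2\sqrt q$, and it
acts on $V_l$ by $\pm\lambda_l(\sigma)$ for $l\neq q$.

\begin{thm}[{\cite[Theorem 17.1]{Liu}}]\label{liu}
There is $\sigma_0<1$ such that no $L$-function of a Hecke character of finite
order of $k$ vanishes in $\mathrm{Re}\,s>\sigma_0$.
\end{thm}

\begin{prop}\label{char}
There are integers $e,l_0$, depending only on $k$, such that the following holds
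whenever $l>l_0$ and $V_l$ is defined. There are an imaginary quadratic field
$L$, independent of $l$, with $H_L\subset k$, and a ring homomorphism
$\iota_l:\overline\Z\to\overline\F_l$, such that
$$\lambda_l^e(\mfa)=\iota_l(\delta)^e\qquad
\text{if $\mfa$ is prime to $l$ and $\mathrm{Norm}_{k/L}\,\mfa=\delta\cO_L$.}$$
\end{prop}

\begin{proof}
We follow \cite{Mo} and \cite[\S5]{AM}. Take $l_0\geq5$ larger than the primes
ramified in $k$. Inertia away from $l$ acts through automorphisms of the
reduction, so $\lambda_l^{12}$ is unramified outside $l$. For $v\mid l$, the
surface has a model with good reduction over the extension of degree $12$ of
$k_v^{\rm nr}$. By \cite[Corollaire 3.4.4]{Ray}, $\lambda_l^{12}$ equals
$\psi_1^a\psi_2^b$ on inertia at $v$, where $\psi_1,\psi_2$ are the fundamental
characters of level two and $0\le a,b\le12$. If $v$ has odd residue degree, this
character equals its $l$-th power, and so its square is $(\psi_1\psi_2)^{a+b}$.
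In either case, having fixed $\iota_l$, class field theory gives
$\lambda_l^{24}(\alpha\cO_k)=\iota_l(\alpha^\varepsilon)$ for some
$\varepsilon\in\Z[\Gal(k/\Q)]$ with coefficients in $[0,24]$.

Put $e=24h_k$. Fix finitely many completely split primes $\mfq$ representing all
ideal classes, and write $\mfq^{h_k}=\alpha\cO_k$. View $\beta_\mfq$ as an
algebraic integer, chosen so that
$\iota_l(\beta_\mfq^e)=\iota_l(\alpha^\varepsilon)$. Both numbers lie in a fixed
finite set, so they are equal if $l_0$ is large. Thus
$\mfq^\varepsilon=\beta_\mfq^{24}\cO_k$.

Suppose that no $\beta_\mfq^e$ is rational (type 3). Then $L=\Q(\beta_\mfq)$ lies
in $k$, and $\varepsilon$ is $24$ times the sum over a coset of $\Gal(k/L)$.
So $L$ depends neither on $\mfq$ nor on $l$. Each $\mathrm{Norm}_{k/L}\,\mfq$ is
generated by $\beta_\mfq$ or its conjugate, whence $H_L\subset k$. The assertion
follows, after composing $\iota_l$ with complex conjugation if necessary.

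Otherwise $\varepsilon=12\sum\sigma$ (type 2). Put $t=l^{1/(2e)}$. For every
completely split $q$ with $5\le q\le t$, the relation
$\iota_l(\beta_\mfq^e-q^{e/2})=0$ forces $\beta_\mfq^e=q^{e/2}$, and hence
$\beta_\mfq^2=-q$. If $l=p$, then $-q$ is a square modulo $l$. If $l\mid d$, it is a
non-square, because $\Q_l\otimes\Q(\beta_\mfq)$ embeds in a division algebra. So
the non-trivial character $\psi(\mfa)=(\Nm\mfa/l)$ is constant on these $\mfq$.
For a fixed non-zero smooth $w\ge0$ supported in $[1/2,1]$ we obtain
$|\sum_\mfa\Lambda(\mfa)\psi(\mfa)w(\Nm\mfa/t)|\gg t$.
The explicit formula and Theorem \ref{liu} bound this sum by
$O(t^{\sigma_0}\log l)$. Hence $l$ is bounded.
\end{proof}

\section{A covering and a CM point on it}\label{sec:cover}

We treat two situations together.

(I) $X=M^B$, and $N$ is the product of the primes $l>l_0$ dividing $d$.

(II) $X=M_0^B(p)$, $d$ is bounded in terms of $k$, and $N=p$.

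\noindent
In both, the part of $d$ prime to $N$ is bounded. We keep the non-CM point
$x\in X(k)$, and we aim at a contradiction for large $N$.

Let $\cO'$ be $\cO$ in (I) and the Eichler order of level $p$ in (II).
For $l\mid N$ the group $\Gt_l=(\cO'_l/\mathrm{rad})^\times/\F_l^\times$ is cyclic
of order $l\pm1$. Put $\Gt=\prod\Gt_l$ and
$U=\ker(\widehat{\cO'}{}^\times\to\Gt)$. Let $\Yt\to X$ be the Shimura curve of
level $U$ over $\Q$. Its geometric components are permuted transitively by
$\Gt$, and they are defined over the multiquadratic field
$k_0=\Q(\sqrt{(-1)^{(l-1)/2}l}:l\mid N)$.

Choose $y\in\Yt(\Qb)$ above $x$, and let $Y$ be its component. The stabilizer of
$Y$ is $G=\prod G_l$, where $G_l=\Gt_l^2$. The Fuchsian group of $Y$ has no
elliptic elements, since its traces are $\pm2$ modulo each $l\mid N$.
If $n=\#G$ and $g$ is the genus of $Y$, then
$$n=N^{1+o(1)},\qquad g=N^{2+o(1)}.$$
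For $m$ prime to $dN$, let $T_m$ be the Hecke correspondence on $\Yt$ given by all
isogenies of norm $m$. Put
$$R=N^{1-1/500}.$$

\begin{prop}\label{anchor}
There is $z\in Y(\Qb)$, whose image in $X$ has endomorphism ring $\cO_L$, with
the following properties.

(1) The Galois conjugates of $(z,y)$ lie in $\lesssim1$ orbits of $\Gt$ acting diagonally.

(2) For $\gtrsim R^2$ primes $q\nmid dN$ there are $\gamma\in\Gt$ and $c\ll R$,
prime to $dN$, such that the places above $q$ contribute $\gtrsim1$ to the
arithmetic intersection of $y$ and $\gamma T_cz$.
\end{prop}

\begin{proof}
There are $\gg R^2/\log N$ primes $q\le R^2$, $q\nmid 6dN$, which split completely
in $k$. For each, choose $\mfq$ and a generator $\delta$ of
$\mathrm{Norm}_{k/L}\,\mfq$, and let $t$ be the trace of $\beta_\mfq$. By
Proposition \ref{char} there are $e$-th roots of unity $\zeta_l$ with
$$\iota_l(t-\zeta_l\delta-\bar\zeta_l\bar\delta)=0\qquad(l\mid N).$$
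For each of the $e^{\omega(N)}$ tuples $(\zeta_l)$, these conditions define a
sublattice of $\Z\times\cO_L$ of index at least $N$. Consider its points of length
$O(R)$, and put $c_0=1/(3e^2)$. If they span a space of dimension three, there are
$O(R^3/N)$ of them. If not, and the second minimum exceeds $N^{c_0}$, there are
$O(R+R^2N^{-c_0})$. We discard the primes arising in these two cases.

In the remaining case the points lie in a plane spanned by two lattice vectors
of length at most $N^{c_0}$. Some $\zeta$ equals $\zeta_l$ for a set of $l$ with
product at least $N^{1/e}$. Taking norms, we see that
$t-\zeta\delta-\bar\zeta\bar\delta$ vanishes on both vectors, hence on the plane.
So $\zeta\delta+\bar\zeta\bar\delta$ is rational for all $\delta\in L$, that is,
$\zeta\in L$. Changing the generator, we get $t=\delta+\bar\delta$.

Let $N_1$ be the product of the $l\mid N$ with $\iota_l(\delta^e-\bar\delta^e)=0$.
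A given $N_1$ confines $\delta$ to $e^{\omega(N)}$ lattices of index at least $N_1$,
each with $O(R+R^2/N_1)$ relevant points. So we may also assume
$N_1\le(2e)^{\omega(N)}\log^2N\lesssim1$.

For each of the $\gg R^2/\log N$ primes which are left, the reduction of $y$ is
ordinary. Its canonical lift has as endomorphism ring an order containing
$\Z[\delta]$, of conductor $c\ll R$. Here $c$ is prime to $dN$: such orders are
maximal at the primes of $d$, and $c<p$ in (II). Thus the lift lies in $T_cz'$ for a
point $z'\in\Yt$ with CM by $\cO_L$. Normalize the action of $\cO_L$ by the tangent
space. Then $\beta_\mfq$, being inseparable, is $\delta$. The ring $\cO_L$ acts on
the subgroup $V_l$ of $z'$ through $\iota_l$ or its conjugate. Comparing the actions
of $\beta_\mfq^e$ shows that it acts through $\iota_l$ when $l\nmid N_1$.

The group $\Gal(\Qb/k)$ acts on the fibre above $x$ through the characters
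$\lambda_l^2\theta_l^{-1}$, where $\theta_l$ is the cyclotomic character.
The image of $z'$ in $X$ is rational over $H_L\subset k$. By the main theorem of
complex multiplication, its characters satisfy the formula of Proposition
\ref{char} for $l\nmid N_1$. So the conjugates of $(z',y)$ lie in
$\lesssim e^{\omega(N)}N_1\lesssim1$ orbits of $\Gt$.

The point $y$ and the lift are defined over an extension of $\Q_q$ with bounded
ramification, so they meet with multiplicity $\gg1$ at the chosen place. The same
holds for every conjugate pair in $\Gt(z',y)$, and these form a proportion
$\gtrsim1$ of all conjugates. Finally the points $z'$ lie in $\lesssim1$ orbits of
$\Gt$. We take $z\in Y$ in an orbit which occurs most often.
\end{proof}

\section{Heights on the covering}\label{sec:heights}

We use adelic metrics as in \cite{Z1}, \cite{Z2}. Metrize $\omega_Y$ by the
hyperbolic metric and by the relative dualizing sheaf of the moduli stack of
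QM-abelian surfaces over $\Z$. By the Kodaira--Spencer isomorphism, the resulting
height is the Faltings height up to $O(\log N)$. After rescaling at infinity by a
factor $N^{O(1)}$, we get a nef bundle $\bar\omega$ whose height $h$ satisfies
$h\ge\log N$. The formula for the self-intersection of the Hodge bundle \cite{KRY}
gives $\bar\omega^2\ll g\log N$. Put $\bar\xi=\bar\omega/(2g-2)$.

An isogeny of norm $m$ changes $h$ by $O(\log mN)$. Also $h(z)\lesssim1$, because the
surface of $z$ is a product of elliptic curves with CM by $\cO_L$.
For a nef $\bar\cM$ of positive degree on a curve, the essential minimum satisfies \cite{Z2}
\begin{equation}\label{zhang}
\frac{\bar\cM^2}{2\deg\cM}\le\mathrm{ess}(\bar\cM)\le\frac{\bar\cM^2}{\deg\cM}.
\end{equation}
So infinitely many points of $Y$ have $h\ll\log N$.

\begin{lem}\label{discs}
For $u\in Y(\Qb)$ and a finite place $v$, there is an analytic map from the open
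unit disc to $Y$, sending $0$ to $u$, whose derivative at $0$ has norm $1$.
In situation (II) with $v\mid p$, the norm is $|p|^3$ instead.
\end{lem}

\begin{proof}
The moduli stack is semistable. Take the largest open disc about the point inside
its residue disc or annulus. Coverings which are \'etale on the model split over
it, and so do cyclic coverings of degree prime to $v$. This leaves the case
$v\mid p$. On the subdisc of radius $|p|^3$, the universal surface is constant
modulo $p^3$. By smoothness, a $p$-torsion point at the centre lifts to a section
$P$ with $pP\equiv0\bmod p^3$. The formal logarithm gives $pP=pP'$ with
$P'\equiv0\bmod p^2$. Then $P-P'$ is a torsion section through the given point.
So the covering splits over the subdisc.
\end{proof}

Identify $u\in Y(\Qb)$ with $u-\xi$ in the Jacobian $J$ of $Y$, tensored with $\R$.
Let $\langle\ ,\ \rangle$ be the N\'eron--Tate pairing, and put $\hh(u)=\langle u,u\rangle$.
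For $u\ne u'$ let $i(u,u')\ge0$ be the intersection number on the smooth model over $\Z[1/dN]$.

\begin{lem}\label{mumford}
We have $\hh(u)=\frac{g}{g-1}h(u)+\Ot(1)$, and for $u\ne u'$,
$$\langle u,u'\rangle\le\Ot\Bigl(\frac{h(u)+h(u')}{g}\Bigr)-i(u,u').$$
\end{lem}

\begin{proof}
Let $\mu_v$ be the curvature of $\bar\xi$. Give $\cO(u)$ the metric $\bar u$ with
curvature $\mu_v$ whose Green functions have $\mu_v$-mean zero. The
Faltings--Hriljac formula says
$$\langle u,u'\rangle=-(\bar u-\bar\xi)(\bar u'-\bar\xi)
=\frac{h(u)+h(u')}{2g-2}-\bar\xi^2-\bar u\cdot\bar u'.$$
At a finite place, the Green function is a non-negative intersection term plus
the Green function $G_v$ of the skeleton. At an infinite place, call the whole
function $G_v$. For $v\nmid dN\infty$ we have $G_v=0$. For the other $v$ we claim that
\begin{equation}\label{green}
G_v\ge-O(g^{-1}\log N),\qquad G_v(u,u)=O(\log N),
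\end{equation}
where the logarithmic singularity is removed in the second formula if $v\mid\infty$.

Let $v\mid\infty$. Then $G_v=c_v\int_0^\infty(K_t-1)\,dt$, where $c_v\asymp1/g$ and
$K_t$ is the heat kernel relative to $\mu_v$. The first eigenvalue is at least
$3/16$ by Selberg and Jacquet--Langlands. The injectivity radius is $\gg1$ because
traces are integers. Use $K_t\ge0$ for $t\le C\log N$, and the spectral gap
afterwards; this gives the lower bound. The bound on the diagonal follows from the
same two facts.

Let $v\mid l\mid d$, and put $G_l=1$ if $l\nmid N$. By \v Cerednik--Drinfeld
\cite{BC}, the skeleton of $Y/G_l$ is a congruence quotient of the Bruhat--Tits tree,
with bounded stabilizers and $\asymp g/\#G_l$ edges. The covering $Y\to Y/G_l$ comes
from the first Drinfeld covering, which is totally ramified along each edge \cite{Te}.
So $Y$ has the same graph, with edges of length $\asymp1/\#G_l$. The total
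conductance is therefore $\asymp g$, and $\mu_v$ is the stationary measure on the
vertices. The random walk has a uniform spectral gap, by the Ramanujan bound in
weight two. Hence the previous argument applies on the vertices. Inside the
edges, $G_v$ is obtained by bilinear interpolation, plus a non-negative term at
most the length of an edge.

Let $v\mid p$ in (II). The skeleton has two vertices, which carry $\mu_v$, joined by
$\asymp p$ edges of length $\asymp1/p$ \cite[Theorem 4.10]{Bu}. The resistance
between the vertices is $O(1/g)$, and (\ref{green}) follows.

The inequality of the lemma is now clear. Moreover $-\bar u^2$ is, up to $\Ot(1)$, the
height of $u$ for the dualizing sheaf of a semistable model of $Y$. That height is
$h(u)+O(\log N)$. One inequality holds because integral forms pull back to integral
forms, and the other by Lemma \ref{discs} and the Schwarz lemma.
\end{proof}

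\section{Hecke curves}\label{sec:hecke}

On $\End(J)\otimes\R$ put $(s,s')=\frac1{2g}\mathrm{tr}(s^*s'\mid H^1(Y))$ and
$\|s\|^2=(s,s)$, where $*$ is the Rosati involution. If $C,C'\subset Y\times Y$ are
curves of degrees $d_1,d_2$ and $d_1',d_2'$ over the two factors, then
$2g\,(C,C')=d_1d_2'+d_2d_1'-C\cdot C'$. If $C$ is reduced and contains no fibre,
adjunction and the Hurwitz formula give $C^2\ge-(2g-2)\min(d_1,d_2)$. Hence
\begin{equation}\label{adj}
\|C\|^2\le\min(d_1,d_2)+d_1d_2/g.
\end{equation}
A \emph{Hecke curve} is the image in $Y\times Y$ of the graph of an element of
$B^\times$ of positive norm. Its two degrees are equal. It is defined over $k_0$,
because $U$ contains the scalars and is maximal outside $N$.

\begin{lem}\label{rigid}
Let $C\subset Y\times Y$ be a reduced curve over $k_0$ containing no fibre, with
$d_1,d_2\le g/\log^3N$. Then its components are Hecke curves.
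\end{lem}

\begin{proof}
Take a prime $q\nmid dN$ with $q\ll\log N$, and put $T=T_q^2$. By Eichler--Shimura,
$T=\mathrm{Fr}_q^2+2q+q^2\mathrm{Fr}_q^{-2}$ on Tate modules. Since $\mathrm{Fr}_q^2$
fixes $k_0$, the correspondences $C$ and $T$ commute on $J$. So the divisors
$CT(u)+TC(u')$ and $CT(u')+TC(u)$ are linearly equivalent for all $u,u'$. Their
degree is $o(g)$, while the gonality of $Y$ is $\gg g$ \cite{Ab}. Hence they are
equal. As there are no fibres, $CT=TC$ as cycles.

Let $r(u)$ be the total ramification above $u$ of the first projection of the
normalization of $C$. Since $T$ is \'etale on both sides, comparing the branches of
$CT$ and $TC$ gives $\sum_{u'\in Tu}r(u')=(q+1)^2r(u)$. If $r\neq0$, the set where
$r$ is maximal is then finite and $T$-stable. But $T$ has no finite orbit. So the
first projection is \'etale, and by symmetry so is the second. Each component thus
comes from the commensurator of the Fuchsian group, which is the image of $B^\times$.
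\end{proof}

An \emph{orbit} is the reduced union of the translates of a Hecke curve under the
diagonal action of $G$. Let $\cE\subset\End(J)\otimes\R$ be the span of the orbits;
its elements commute with $G$. Let $\cH$ be the finite set of orbits of degree at
most $N^{11/10}$. For a formal sum $\tau=\sum_{T\in\cH}c_TT$ put
$$|\tau|_1=\sum|c_T|\deg T,\qquad|\tau|_2^2=\sum c_T^2\deg T.$$

For $T\in\cH$ let $m(T)$ be the norm of the primitive isogeny which it induces.
At a prime $l\mid N$ not dividing $m(T)$, the orbit transports the level structure
and shifts it by a fixed element of $\Gt_l$. If $l\mid m(T)$ there are two cases.
The orbit may be given at $l$ by an Atkin--Lehner element (\emph{type $w$}). This
inverts $G_l$, so $l$ contributes a factor $\asymp l$ to the number of components.
Otherwise we are in (II), and $T=U_pT_0$ or $U_p^*T_0$ with $p\nmid m(T_0)$; all other
Iwahori double cosets give orbits of degree $\gg p^2$. In every case
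$\deg T=N^{o(1)}m(T)$.

Let $\mathrm{cr}(T,T')$ count the pairs of distinct branches of $T$ and $T'$ through
a common point. Such branches are transversal, so
\begin{equation}\label{gram0}
(T,T')=\tfrac{g-1}{g}\,1_{T=T'}\deg T+\frac{\deg T\deg T'}g-\frac{\mathrm{cr}(T,T')}{2g}.
\end{equation}

\begin{lem}\label{gram}
Let $T,T'\in\cH$, $m=m(T)$ and $m'=m(T')$.

(1) We have $\mathrm{cr}(T,T')\lesssim N\sqrt{mm'}+mm'$, except possibly in (II) when
$p$ divides both $m$ and $m'$.

(2) There is a symmetric matrix $E$ with $\sum_{T'}|E(T,T')|\le1/2$ such that
$$(T,T')=1_{T=T'}\deg T+E(T,T')+\Ot(N^{-11/10}\deg T\deg T').$$
\end{lem}

\begin{proof}
(1) The argument also covers a pair $U_pT_0$, $U_p^*T_0'$. Let $N_0$ be the product of
the $l\mid N$ at which both orbits have type $w$. Two branches through $(u,u')$ give
isogenies $\phi\neq\pm\phi'$. Then $\alpha=\hat\phi'\phi/N_0$ is an endomorphism of
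the image of $u$ in $X$, not in $\Z$, of norm $\nu=mm'/N_0^2$.

For $l\mid N/N_0$, the trace of $\alpha$ is determined modulo $l$ up to sign. Indeed,
it is $0$ if exactly one orbit has type $w$. Otherwise $T$ and $T'$ prescribe the
ratio of the unit parts of the eigenvalues of $\alpha$ modulo $l$. So there are
$\lesssim1+\sqrt{mm'}/N$ possible traces.

Fix the trace, and the index $j$ of $\Z[\alpha]$ in the endomorphism ring. By
Eichler's embedding formula there are $\lesssim\sqrt\nu/j$ such points of $X$.
Given $\alpha$, there are $\lesssim j$ choices for $\ker\phi$. Finally there are
$\lesssim NN_0$ lifts $(u,u')$. Multiplying these bounds and summing over $j$ gives (1).

(2) For the pairs just treated with $mm'>N^{1/5}$, put $E=0$ and use (\ref{gram0}).
If $mm'\le N^{1/5}$, put $E=-\mathrm{cr}/2g$. Counting all traces, we see that $T$ has
$\lesssim Nmm'$ crossings with all orbits of a given $m'$ together. So the row sums of
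$E$ are $\lesssim N^{-3/5}$.

In the remaining pairs, $T$ is $U_pT_0$ or $U_p^*T_0$, and $T'$ is of the same kind or
of type $w$. Let $J'$ be the part of $J$ on which $G^2$ acts trivially. It has
dimension $O(p)$. The operator $U_p$ has norm at most $\sqrt p$ outside the $p$-old
part, and at most $p$ on that part, whose dimension is bounded. By Cauchy--Schwarz
and (\ref{adj}), $J'$ contributes $\Ot(\sqrt{mm'/p})$ to $(T,T')$. On the complement
of $J'$, orbits of type $w$ vanish and $U_p^*U_p=p$. Hence $(T,T')$ equals $0$ or
$p\,(T_0,T_0')$, up to $\Ot(\sqrt{mm'/p})$. Since $m,m'\ge p$, this suffices, with $E=0$.
\end{proof}

For $s\in\cE$, pulling back the canonically metrized Poincar\'e bundle gives
$\bar\cP_s$ on $Y\times Y$ with height $\langle su,u'\rangle$, and a nef
$\bar\Theta_s$ on $Y$ with height $\hh(su)$. We have $\cP_s\cdot C=2g\,(s,C)$ and
$\deg\Theta_s=2g\|s\|^2$. Put
$$Q(s)=\bar\xi\cdot\bar\Theta_s\ge0,\qquad\nn s^2=\|s\|^2+Q(s)+Q(s^*).$$
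Let $\e_G$ be the average over $G$. Stabilizers in $G$ have order at most $3$, so
Lemma \ref{mumford} gives
\begin{equation}\label{inv}
\hh(\e_Gu)\lesssim h(u)/n.
\end{equation}

\begin{lem}\label{norms}
(1) Let $\tau=\sum_{\cH}c_TT$ and $K=|\tau|_2^2+|\tau|_1^2/g$. Then
$\nn\tau^2\lesssim K$, and $\hh(\tau u)\lesssim Kh(u)$ for non-CM $u$.

(2) For $s\in\cE$ we have $\hh(su)\lesssim\max(h(u),N)\,\|s\|\nn s+\nn s^2$.
\end{lem}

\begin{proof}
(1) We may assume $c_T\ge0$. For non-CM $u$, the points of the divisors $Tu$ are
all distinct and have height $\ll h(u)$. So Lemma \ref{mumford} gives the bound for
$\hh(\tau u)$. By (\ref{gram0}), $\|\tau\|^2\le K$. The nef bundle
$\bar\Theta_\tau+K\bar\omega$ thus has degree $O(Kg)$ and essential minimum
$\lesssim K$. Its square is at least $2K\,\bar\omega\cdot\bar\Theta_\tau$, so
(\ref{zhang}) gives $Q(\tau)\lesssim K$. The same applies to $\tau^*$.

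(2) Put $\bar Z=\frac1n\sum_{\gamma\in G}\overline{\gamma u}$ and
$\bar\cM=\bar\Theta_s-2g\|s\|^2\bar\xi$. Both $\bar Z-\bar\xi$ and $\bar\cM$ have
degree zero. We have $-(\bar Z-\bar\xi)^2\lesssim h(u)/n$ by (\ref{inv}), and
$-\bar\cM^2\le4g\|s\|^2Q(s)$ by nefness. The Hodge index theorem gives
$$\bar\Theta_s\cdot\bar Z\lesssim Q(s)+\|s\|^2h(u)+\|s\|\sqrt{Nh(u)Q(s)}.$$
By (\ref{green}), the left side is at least $\hh(su)-\Ot(\|s\|^2)$.
\end{proof}

\section{An equivariant inequality of Vojta type}\label{sec:vojta}

Write $\hat\chi(m\bar\cL)$ for the arithmetic Euler characteristic of $H^0(m\cL)$ with
the supremum norms. Subscripts $1,2$ denote pull-back from the factors of $Y\times Y$.

\begin{lem}\label{HS}
Let $\bar\cL=\bar\cL'-\bar\Theta_1$ on $Y\times Y$, where $\bar\cL'$ and $\bar\Theta$
are semipositive and $\cL$ is ample. Then
$\hat\chi(m\bar\cL)\ge\frac16\bar\cL^3m^3-o(m^3)$.
\end{lem}

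\begin{proof}
Both sides are continuous in the metrics, and we may enlarge the base field. So we
may assume that $\bar\Theta$ comes from a projective model $\mathcal Y$. Take an
elliptic curve with good reduction everywhere. Its canonical metric descends to a
nef metric on $\cO(1)$ over $\mathbb P^1$ with self-intersection $0$. This is the
model metric at the finite places, and its curvature dominates a smooth volume form
at infinity. Let $\bar\cM$ be its pull-back by a finite morphism
$\mathcal Y\to\mathbb P^1$ over the ring of integers; such a morphism exists by \cite{CMPT}.

After a uniformly small change, $\bar\Theta$ is smooth at infinity and flat near the
ramification points. Then $\bar\cL+t\bar\cM_1$ is semipositive for large $t$.
Rescaling the metric of $\bar\cL$ changes both sides of the lemma equally, so we may
assume this bundle nef. Yuan's inequality \cite[Theorem 2.2]{Y} says that
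$\hat\chi(m(\bar{\mathcal A}-\bar{\mathcal B}))\ge
\frac16(\bar{\mathcal A}^3-3\bar{\mathcal A}^2\bar{\mathcal B})m^3-o(m^3)$ for ample
$\bar{\mathcal A},\bar{\mathcal B}$. It extends by continuity to
$\bar{\mathcal A}=\bar\cL+t\bar\cM_1$ and $\bar{\mathcal B}=t\bar\cM_1$. Since
$\bar\cM^2=0$, the bracket is $\bar\cL^3$.
\end{proof}

\begin{prop}\label{vojta}
Let $N^{-11/20}\le\rho\le\rho'$ and $1/\rho\le b\le\rho g$. Let $s\in\cE$ satisfy
$\nn s\le1$ and
$$-\rho'\deg T\le(s,T)\le\rho\deg T\qquad(T\in\cH).$$
Let $u,u'\in Y(\Qb)$ with $u'$ non-CM. If $0<I\le\rho g$ and $0<I'\le b/n$, then
$$\langle su,u'\rangle\lesssim(I+\rho)h(u)+\Bigl(I'+\frac bg\Bigr)h(u')
+\frac{(\rho^2b+\rho')N}{II'}+1.$$
\end{prop}

\begin{proof}
Put $a=\rho g$, $\kappa=\lceil\log^2N\rceil$ and
$\bar\cL=\kappa(a\bar\xi_1+b\bar\xi_2)-\bar\cP_s$. By approximation we may take all
coefficients rational.

\emph{Step 1: $\frac\kappa4(a\xi_1+b\xi_2)-\cP_s$ is nef.}
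Let $C$ be irreducible over $k_0$ and not a union of fibres. We need
$2g\,(s,C)\le\frac\kappa4(ad_1+bd_2)$. If $\max(d_1,d_2)>g/\log^3N$, then (\ref{adj})
gives $g\|C\|\ll\sqrt{gd_1d_2\log^3N}$, which suffices because $ab\ge g$. Otherwise
$C$ is a Hecke curve by Lemma \ref{rigid}. As $s$ commutes with $G$, we may replace $C$
by its orbit $T$. If $T\in\cH$, use the hypothesis. If not, (\ref{adj}) gives
$\|T\|\le2N^{-11/20}\deg T$.

\emph{Step 2: a lower bound for $\hat\chi$.}
For $\epsilon>0$ we have
$$\epsilon\hh(u')-\langle su,u'\rangle=\epsilon\hh(u'-su/2\epsilon)-\hh(su)/4\epsilon,$$
and the corresponding identity of metrized bundles. So Lemma \ref{HS} applies to
$\bar\cL$ plus the bundle with height $\epsilon\hh(u')$. We run the rest of the proof
for this sum and let $\epsilon\to0$; we omit $\epsilon$ from the notation.

The bundle $\bar\cP_s$ is flat on the fibres, and $\xi$ is the origin of $J$. So the
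Faltings--Hriljac formula gives $\bar\xi_i\bar\xi_j\bar\cP_s=0$,
$\bar\xi_1\bar\cP_s^2=-Q(s)$ and $\bar\xi_2\bar\cP_s^2=-Q(s^*)$. Hence
\begin{equation}\label{lower}
\liminf 6m^{-3}\hat\chi(m\bar\cL)\ge\bar\cL^3\ge-\Ot(a)-\bar\cP_s^3.
\end{equation}

\emph{Step 3: the points with $h_{\bar\cL}\lesssim\rho$ are Zariski dense.}
Take any $u_1,u_2$ of height $O(\log N)$, and a prime $q\asymp N^{10}$. The operator
norm of $s$ is at most $\sqrt{2g}$, and that of $T_q^2$ is at most $4q$. So the mean
of $\langle su_1,u_3\rangle$ over $u_3\in T_q^2u_2$ is $O(N^{-8})$. Some $u_3$
therefore has $h_{\bar\cL}(u_1,u_3)\lesssim\rho$. There are infinitely many $u_1$ and
$u_2$, which proves the density.

By evaluation at these points, every subspace of $H^0(m\cL)$ of dimension $r$ has
$\hat\chi\le\Ot(rm\rho)+o(m^3)$. Here $r\lesssim abm^2$. Apply Steps 1--3 with
$(-s,\rho',1/\rho')$ in place of $(s,\rho,b)$. Comparison with (\ref{lower}) gives
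\begin{equation}\label{cube}
\bar\cP_s^3\le\Ot(\rho'g).
\end{equation}

\emph{Step 4: jets at the $n$ points $(\gamma u,\gamma u')$.}
Filter $H^0(m\cL)$ by the order $j<mI'$ of vanishing along the $n$ disjoint fibres
$Y\times\{\gamma u'\}$, $\gamma\in G$. We have $nI'\le b$. So, by Step 1 and Kodaira
vanishing, each graded piece is the full space of sections on these fibres. On the
fibre through $\gamma u'$, filter further by the order $i<mI$ at $\gamma u$. All
these orders occur, because $I\le a$. We obtain $(1+o(1))\,nII'm^2$ graded lines. Each
is mapped by a leading Taylor coefficient to the fibre of
$m\cL+i\omega_1+j\omega_2$ at $(\gamma u,\gamma u')$.

We bound the norms of these maps by Cauchy's inequality. At a finite place use the
bidisc of Lemma \ref{discs}. On it $\bar\cL$ has a frame of constant norm, since the
canonical metrics are flat on discs. At infinity use a bidisc of radius $1/g$. The
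Bergman kernel of $Y$ is $O(1)$, so there is a frame whose logarithmic norm varies by
$\Ot(\rho+1)$. Since $s$ commutes with $G$, the $n$ points have the same height. So each
line has arithmetic degree at most
$$m\bigl(h_{\bar\cL}(u,u')+\Ot(Ih(u)+I'h(u')+\rho+1)\bigr).$$

It remains to bound the rest of $H^0(m\cL)$. Let $S$ be the subscheme which is given
near each $(\gamma u,\gamma u')$ by $t_1^{mI}=t_2^{mI'}=0$, where $t_1,t_2$ are local
parameters. The filtration above shows that $H^0(m\cL)\to H^0(S,m\cL)$ is onto. Its
kernel is bounded by Step 3. Filter the quotient by the monomials $t_1^it_2^j$,
ordered by $j$ and then by $i$; the graded lines obey the bound just proved. Together
with (\ref{lower}) and (\ref{cube}), this gives
$$-\Ot(\rho'g)\le\Ot(ab\rho)+nII'\bigl(h_{\bar\cL}(u,u')+\Ot(Ih(u)+I'h(u')+\rho+1)\bigr).$$
Finally $h_{\bar\cL}(u,u')=\kappa\,\frac{ah(u)+bh(u')}{2g-2}-\langle su,u'\rangle$.
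\end{proof}

Let $\T\subset\cE$ be the commutative algebra spanned by those $\gamma T_m$, with
$\gamma\in\Gt$, which preserve $Y$. Call a sum
$W=\sum_{m\le N^{21/20}}\sum_\gamma c(m,\gamma)\gamma T_m$ of such operators \emph{short} if
$$c(m,\gamma)\ge0,\qquad\sum_\gamma c(m,\gamma)\lesssim m^{-1}(1+m/N)^{-2}.$$
Then $|W|_1\lesssim N$ and $|W|_2\lesssim1$, so $\nn W\lesssim1$ by Lemma \ref{norms}.

\begin{cor}\label{short}
Let $W$ be short and $H\ge N^{1+1/1000}$. If $u,u'$ are non-CM points of height $O(H)$, then
$-\langle Wu,u'\rangle\lesssim N^{-1/3000}H$.
\end{cor}

\begin{proof}
By (\ref{gram0}) and Lemma \ref{gram} (1), $-(W,T)\lesssim N^{-1/2}\deg T$ for
$T\in\cH$. Also $(W,T)\lesssim\deg T$. Apply Proposition \ref{vojta} to
$-W/N^{o(1)}$ with $\rho=N^{-1/2}$, $\rho'=1$, $b=n$ and $I=I'=N^{-1/3000}$.
\end{proof}

\section{Almost orthogonality to the CM point}\label{sec:orth}

\begin{prop}\label{orth}
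Let $H\ge N$, and let $u\in Y(\Qb)$ be a non-CM point of height $O(H)$. Then
$$|\langle sz,u\rangle|\lesssim N^{-1/80}\sqrt H\,\nn s\qquad(s\in\cE).$$
\end{prop}

\begin{proof}
Put $F(s)=\langle sz,u\rangle$. For $\eta\in\{N^{-1/60},N^{-1/80}\}$ put
$\rho=\eta^3\sqrt H/N$. Take $\rho'=\rho$, $b=1/\rho$, $I=\eta\sqrt H$ and
$I'=\eta/\sqrt H$ in Proposition \ref{vojta}. This gives
\begin{equation}\label{flat}
|F(s)|\lesssim\eta\sqrt H\quad\text{if $\nn s\lesssim1$ and
$|(s,T)|\lesssim\rho\deg T$ for all $T\in\cH$.}
\end{equation}

We next show that a sum $\Sigma$ of distinct elements of $\cH$, of total degree $M$, satisfies
\begin{equation}\label{sparse}
-F(\Sigma)\lesssim\sqrt H\,(N^{-1/60}\sqrt M+N^{-11/20}M).
\end{equation}
If $M>N^{11/10}$, use $F(\Sigma)^2\le\hh(z)\hh(\Sigma^*u)$ and Lemma \ref{norms} (1).
Otherwise take $\eta=N^{-1/60}$ and put $P=1/(\rho\sqrt M)$, so that
$P^2M\le N^{11/10}$. If $P\le\log^3N$, then Lemmas \ref{gram} (2) and \ref{norms} (1)
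show that (\ref{flat}) applies to $\Sigma/\sqrt M$.

Let $P>\log^3N$. Here we use the complex multiplication of $z$. If a prime $q\nmid dN$
is the norm of an element of $\cO_L$, then $z\in\gamma_qT_qz$ for some
$\gamma_q\in\Gt$. For each $T$ in $\Sigma$ there are $\gg P/\log P$ such primes
$q\in[P,2P]$ not dividing $m(T)$. For each of them, $T\circ\gamma_qT_q$ is an element
of $\cH$, which together with $q$ determines $T$. Replace each $T$ by the average of
these elements, and call the result $\Sigma'$. An orbit $T'$ can arise only from
primes dividing $m(T')$. So $\Sigma'$ has coefficients $\lesssim1/P$, and
$|\Sigma'|_1\ll PM$. By the same two lemmas, $\nn{\Sigma'}^2\lesssim M$ and
$|(\Sigma',T)|\lesssim P^{-1}\deg T$. Hence (\ref{flat}) gives
$|F(\Sigma')|\lesssim\eta\sqrt{HM}$. The divisor $\Sigma'z-\Sigma z$ is effective and
consists of CM points. So Lemma \ref{mumford} gives
$F(\Sigma')-F(\Sigma)\lesssim PMH/g\le\eta\sqrt{HM}$. This proves (\ref{sparse}).

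Now let $\nn s\le1$, and take $\eta=N^{-1/80}$. Choose $\tau=\sum_\cH c_TT$ minimizing
$\|s-\tau\|^2+2\rho|\tau|_1$. Comparison with $\tau=0$, and variation of one
coefficient, give
$$\|\tau\|\le2,\qquad|\tau|_1\le\rho^{-1}\le N^{43/80},\qquad
|(s-\tau,T)|\le\rho\deg T\quad(T\in\cH).$$
By Lemma \ref{gram} (2), $|\tau|_2^2\lesssim\|\tau\|^2+N^{-11/10}|\tau|_1^2\lesssim1$.
So $\nn\tau\lesssim1$, and (\ref{flat}) bounds $F(s-\tau)$.

By Lemma \ref{mumford}, the terms with $c_T>0$ contribute at most
$\Ot(H/(\rho g))\lesssim\eta\sqrt H$ to $F(\tau)$. The other terms contribute
$-\int_0^\infty F(\Sigma_t)\,dt$, where $\Sigma_t$ is the sum of the $T$ with $c_T<-t$.
Its degree $M_t$ satisfies $M_t\lesssim\min(t^{-2},Nt^{-1})$, and it vanishes for
$t>|\tau|_2$. Thus $\int\sqrt{M_t}\,dt\lesssim1$ and $\int M_t\,dt\le N^{43/80}$. By
(\ref{sparse}), these terms contribute $\lesssim N^{-1/80}\sqrt H$. Applying all this to
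$s$ and $-s$ completes the proof.
\end{proof}

\section{Heegner points}\label{sec:heegner}

Put $H=\max(h(y),N)$. Let $\Delta$ be the abelian group generated by $\Gt$ and the
Atkin--Lehner involutions at the primes $l\mid d$, $l\nmid N$. Let $\Gamma_z$ be the
stabilizer of $z$ in $\Delta\times\Gal(\Qb/L)$, and let $D$ be the sum of the points of
$\Gamma_zy$. By Proposition \ref{anchor} (1), $D$ consists of $r\lesssim1$ non-CM
points of $Y$, of height $O(H)$. Like $z$, it is defined over $L^{\rm ab}$.

A \emph{form} is a pair $f=(\pi,\vartheta)$. Here $\pi$ is an automorphic representation
of $B^\times$ occurring in the Jacobian $\widetilde J$ of $\Yt$, and $\vartheta$ is a
character of $\Gt$ occurring in $\pi^U$. The central character of $\pi$ is trivial. Let
$a_\pi(m)$ be the eigenvalue of $T_m$. Let $\mathcal F$ be the set of forms with
$\vartheta|_G\ne1$. For $f\in\mathcal F$, the $\vartheta$-eigenspace of $\pi^U$ is
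spanned by one unit vector $v_f$. We decompose $\widetilde J(L^{\rm ab})\otimes\C$
orthogonally by forms $f$ and characters $\chi$ of $\Gal(L^{\rm ab}/L)$, and put
$$\Xi=g\sum_{f\in\mathcal F}\sum_\chi\hh(z_{f,\chi})\,\hh(D_{f,\chi}).$$

Call $(f,\chi)$ \emph{admissible} if $f\in\mathcal F$ and the resulting character of
$\Gamma_z$ is trivial. For the other pairs with $f\in\mathcal F$ we have
$z_{f,\chi}=D_{f,\chi}=0$. By Shimura's reciprocity law, for an admissible pair $\chi$ is
a ring class character, and $v_f$ is an eigenvector of
$\widehat\cO_L^\times\prod_{l\mid d}L_l^\times$ with the character which matches $\chi$.
In particular each $f$ has at most $h_L$ admissible $\chi$.

For admissible pairs we use the following three facts.

(a) If $\pi$ has no CM and $z_{f,\chi}\neq0$, then the $(f,\chi)$-component of
$\widetilde J(L^{\rm ab})\otimes\C$ has dimension one. This is Kolyvagin's theorem in the
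form \cite[Theorem 3.2]{Ne}.

(b) The sign of $L(s,\pi,\chi)$ is $-1$, and
$$g\,\hh(z_{f,\chi})=N^{o(1)}L'(\tfrac12,\pi,\chi).$$
Indeed, by the Gross--Zagier formula \cite[Theorem 1.2]{YZZ}, $\hh(z_{f,\chi})$ is a
constant depending on $L$, times
$L'(\frac12,\pi,\chi)/(\mathrm{vol}(\Yt)L(1,\pi,\mathrm{ad}))$, times the normalized
local toric integrals of $v_f$. Outside $dN$ the data are unramified, and the product of
the integrals is $\asymp1$ (cf.\ \cite[\S3]{CST}). At $l\mid d$, the vector is an
eigenvector of the compact torus, so the integral is $\asymp1$. At $p$ in (II) the torus
is split, and $v_f$ is the new vector of the twist of $\pi_p$ by a component of $\chi$.
The integral is then the squared modulus of a Hecke integral over the squared Whittaker
norm, which is $\asymp1$. The non-vanishing of these integrals gives the sign, by the
theorem of Tunnell and Saito. Finally $L(1,\pi,\mathrm{ad})=N^{o(1)}$ by \cite{HL}.

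(c) The conductor of $L(s,\pi,\chi)$ is $C_0N^2$, with $C_0$ bounded and independent of
$(f,\chi)$. For $\mathfrak l\mid l\mid d$, the Euler factor at $s=\frac12+w$ is
$(1-\Nm\mathfrak l^{-1-w})^{-1}$ if $\vartheta|_{G_l}=1$, and $(1+l^{-1-2w})^{-1}$
otherwise. For in the first case the twisted base change of $\pi_l$ is the Steinberg
representation. In the second case its parameter is the sum of the unramified quadratic
character and a tame character. At each prime above $p$ in (II), it is likewise the sum
of an unramified and a tame character.

\begin{lem}\label{afe}
There is a function $\Psi:\R_{>0}\to\R[G]$ satisfying, in the $\ell^1$-norm,
$$\Psi(t)=2\log(1/t)+O(\log\log N)+\Ot(t^{1/4}),\qquad\Psi(t)=\Ot(t^{-100}),$$
with the following property. Let $\sigma_\mfa$ be the Artin symbol, and put
$$\cW=\sum_{\mfa\subset\cO_L,\ (\mfa,dN)=1,\ \Nm\mfa\le N^{21/20}}
\frac{\Psi(\Nm\mfa/N)}{\Nm\mfa}\,T_{\Nm\mfa}\,\sigma_\mfa .$$
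Then $\cW$ acts on each admissible component by
$N^{o(1)}g\,\hh(z_{f,\chi})+\Ot(N^{-1/2})$.
\end{lem}

\begin{proof}
Apart from the factor at $p$ in (II),
$$L(\tfrac12+w,\pi,\chi)=Z(w)\sum_{(\mfa,dN)=1}\chi(\mfa)a_\pi(\Nm\mfa)\Nm\mfa^{-1-w}.$$
Here $Z(w)$ is the Dirichlet $L$-function of $L/\Q$ at $1+2w$, without its factors at
$dN$, times the factors in (c). We have $Z(0)=N^{o(1)}$. Writing the alternative in (c)
by means of the averages over the $G_l$, we regard $Z(w)/Z(0)$ as an element of $\C[G]$
independent of $(f,\chi)$. For $\mathrm{Re}\,w\ge-1/4$ its norm is $\lesssim1+|w|$. Its
derivative at $0$ has norm $\ll1+\sum_{l\mid N}l^{-1}\log l\ll\log\log N$. Put
$$\Psi(t)=\frac1{\pi i}\int_{(1)}\Bigl(\frac{\sqrt{C_0}}{4\pi^2t}\Bigr)^w
\Gamma(1+w)^2\frac{Z(w)}{Z(0)}\frac{dw}{w^2}.$$
Moving the line to $\mathrm{Re}\,w=-1/4$ or $100$ gives the estimates. Since the sign is
$-1$, the functional equation shows that the eigenvalue of $\cW$ is
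$L'(\frac12,\pi,\chi)/Z(0)$, up to the tail of the series and, in (II), the terms
divisible by $p$. These are $\Ot(N^{-1/2})$ by the Ramanujan bound. Now use (b).
\end{proof}

The operators $T_{\Nm\mfa}\sigma_\mfa$ preserve $Y$. The conjugates of the points of $D$
lie above $O(1)$ points of $X$. Hence $\cW D$ is a sum of $O(1)$ terms $\pm Wu$, with $W$
short and $u\in Y$ non-CM of height $O(H)$. The signs are those of the coefficients of
$\Psi$. By Lemma \ref{norms} (1),
\begin{equation}\label{WD}
\hh(\cW D)\lesssim H.
\end{equation}

\begin{prop}\label{upper}
We have $\Xi\lesssim N^{-1/200}H$.
\end{prop}

\begin{proof}
Let $\e$ be the sum of the primitive idempotents $\e_j$ of $\T$ which either belong to
CM forms or satisfy $Q(\e_j)>N^{1/50}\|\e_j\|^2$. A CM form comes from a field of
discriminant dividing $N$ and a Hecke character of conductor dividing $N$ with prescribed
restriction to $\Q$. So there are $\lesssim N^{3/2}$ of them. Since
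$\sum Q(\e_j)=Q(1)\lesssim1$, we get $\|\e\|^2\lesssim N^{-1/50}$ and $\nn\e\lesssim1$.
Lemma \ref{norms} (2) gives $\hh(\e D)\lesssim N^{-1/100}H$. By Lemma \ref{afe} and
(\ref{WD}), the forms in $\e$ contribute to $\Xi$ at most
$$\Ot\bigl(\hh(\cW D)^{1/2}\hh(\e D)^{1/2}+N^{-1/2}H\bigr)=\Ot(N^{-1/200}H).$$

For the other forms, (a) gives
$\hh(z_{f,\chi})\hh(D_{f,\chi})=|\langle z_{f,\chi},D_{f,\chi}\rangle|^2$. The sum of this
over $\chi$ is the mean of $|\langle z_f,(\sigma D)_f\rangle|^2$ over
$\sigma\in\Gal(L^{\rm ab}/L)$. Translating by $\Gt$, we may assume that $\sigma D$ lies
on $Y$. So it suffices to bound $g\sum_{\e(f)=0}|\langle z_f,u_f\rangle|^2$ for a non-CM
$u\in Y$ of height $O(H)$.

Up to $N^{o(1)}$, this is the squared norm of the functional
$s\mapsto\langle s(1-\e)z,u\rangle$ on the algebra of all $\gamma T_m$, with its
normalized trace form. An operator $\gamma T_m$ which moves $Y$ moves every component.
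It is therefore orthogonal to $\T$ and killed by the functional. So we may restrict to
$s\in(1-\e)\T$. There $\nn s^2\le3N^{1/50}\|s\|^2$, and Proposition \ref{orth} gives
the bound $\Ot(N^{1/50-1/40}H)$.
\end{proof}

\begin{prop}\label{large}
If $H\ge N^{1+1/1000}$, then $\Xi\gtrsim H$.
\end{prop}

\begin{proof}
By (\ref{inv}) and (\ref{WD}), the forms outside $\mathcal F$ contribute $\Ot(N^{-1/2}H)$
to $\langle\cW D,D\rangle$. By Lemma \ref{afe}, it suffices to show
$\langle\cW D,D\rangle\gg H$. All points of $D$ have the same N\'eron--Tate height
$\hh(y)\asymp H$.

Split $\Psi=\Psi^+-\Psi^-$ according to the signs of the coefficients. Take
$\mfa=\cO_L$ and the identity of $G$, and pair each point of $D$ with itself. These
terms give at least $r\hh(y)\log N$. By Corollary \ref{short}, the other terms from
$\Psi^+$ give at least $-o(H)$.

Apply Lemma \ref{mumford} to the terms from $\Psi^-$. Pairs of distinct points cost at
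most $\Ot(H/N)$, and each coincidence costs $\hh(y)$ times its weight. A coincidence
requires an isogeny of norm $\Nm\mfa$ between two of $O(1)$ non-CM points of $X$. The
isogenies between two such points are the multiples of a single one. So
$\Nm\mfa=m_0j^2$ for one of $O(1)$ integers $m_0$, and for each point of $D$, each $\mfa$
and each element of $G$ there are $O(1)$ coincidences. The sum of $\Nm\mfa^{-3/4}$ over
these $\mfa$ is $O(1)$, and $\|\Psi^-(t)\|_{\ell^1}\le O(\log\log N)+\Ot(t^{1/4})$. So
the coincidences cost $O(r\hh(y)\log\log N)$, which is negligible.
\end{proof}

For small heights we need a large sieve inequality.

\begin{lem}\label{sieve}
Fix $\vartheta$ with $\vartheta|_G\neq1$. For complex numbers $x_\pi$ indexed by the
forms $(\pi,\vartheta)$,
$$\sum_{m\le N,\ (m,dN)=1}\frac1m\Bigl|\sum_\pi x_\pi a_\pi(m)\Bigr|^2
\lesssim N\sum_\pi|x_\pi|^2.$$
\end{lem}

\begin{proof}
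Transfer $\pi$ to $\mathrm{GL}_2$. At $l\mid N$, the vectors of principal level $l$ form
an irreducible generic representation of $\mathrm{GL}_2(\F_l)$ which depends only on
$\vartheta$. It is cuspidal, a twist of Steinberg, or a principal series. So each $\pi$
gives a vector-valued cusp form $\Phi_\pi(\tau)=\sum c_\pi(m)e^{2\pi im\tau/N}$ of weight
two on $\Gamma_0(d/(d,N))$, with values in one fixed unitary representation. We normalize
it so that $c_\pi(m)=a_\pi(m)v_m$ for $(m,dN)=1$, with unit Whittaker vectors $v_m$
independent of $\pi$.

The $\Phi_\pi$ are orthogonal. The Rankin--Selberg method gives
$\|\Phi_\pi\|^2\lesssim N^2L(1,\pi,\mathrm{ad})\lesssim N^2$. Let $c(m)$ be the
coefficients of $\Phi=\sum x_\pi\Phi_\pi$. Integrating over $\mathrm{Im}\,\tau\ge1$ gives
$\|\Phi\|^2\gg N\sum_{m\le N}\|c(m)\|^2/m$.
\end{proof}

\begin{prop}\label{small}
If $H\le N^{1+1/1000}$, then $\Xi\gtrsim R$.
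\end{prop}

\begin{proof}
Let $\nu(\gamma,c)$ be the number of primes assigned to $(\gamma,c)$ in Proposition
\ref{anchor} (2). If $\nu(\gamma,c)\geq1$, Lemma \ref{mumford} gives
$$\langle\gamma T_cz,D\rangle\le\Ot(RH/g)-N^{-o(1)}\nu(\gamma,c).$$
By (\ref{inv}) and the Ramanujan bound, the forms outside $\mathcal F$ contribute
$\Ot(\sqrt{RH}/n)$ to this pairing. Both error terms are $\Ot(N^{-1/2000})$. Hence
$$R^2\lesssim\sum_{\gamma,c}\nu(\gamma,c)^2\lesssim
\sum_{\gamma\in\Gt}\ \sum_{c\ll R,\ (c,dN)=1}
\Bigl|\sum_{f\in\mathcal F}\vartheta(\gamma)a_\pi(c)\langle z_f,D_f\rangle\Bigr|^2 .$$
By orthogonality of characters and Lemma \ref{sieve}, the right side is
$\lesssim RN^2\sum_{\mathcal F}|\langle z_f,D_f\rangle|^2$. Each $f$ has $O(1)$
admissible characters, so this is $\lesssim R\,\Xi$.
\end{proof}

\noindent(Proof of Theorems \ref{main} and \ref{disc})

For large $N$, Proposition \ref{upper} contradicts Proposition \ref{large} if
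$H\ge N^{1.001}$. Otherwise it contradicts Proposition \ref{small}, since together they
give $N^{0.998}\lesssim N^{0.996}$. So $N$ is bounded in both (I) and (II).

Now let $k$ be arbitrary, and apply this to its Galois closure. Situation (I) gives
Theorem \ref{disc}. A non-CM point of $M_0^B(p)(k)$ maps to a non-CM point of $M^B(k)$,
so $d$ is bounded in terms of $k$. Situation (II) then bounds $p$.

It remains to list the CM points $(A,i,V)\in M_0^B(p)(k)$. Let $S=\End_\cO(A)$, embedded
in $\C$ by the tangent action, and let $K$ be its fraction field. By Shimura's
reciprocity law, the point generates over $K$ the ring class field of the order which
preserves $V$. Hence $S$ has class number at most $[k:\Q]$, which leaves finitely many $S$,
independently of $B$. If $V$ is not $S$-stable, the order is $\Z+pS$, of class number at
least $(p-1)/3$. So for large $p$ we have $V=A[\mfp]$ with $pS=\mfp\bar\mfp$ and
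$\mfp\ne\bar\mfp$. An automorphism of $\Qb$ which is non-trivial on $K$ replaces $\mfp$
by $\bar\mfp$, and so moves the point. Thus $k$ contains $K$, and therefore the ring
class field of $S$. The converse is again the reciprocity law. \qed

\section{An example and consequences}\label{sec:cons}

Let $d=6$ and $k=\Q(\sqrt{-1})$. Then $M^B$ is the conic $x^2+y^2+3=0$
(cf.\ \cite[\S7]{AM}), and $M^B(k)$ is infinite. The only order which is maximal at $2$
and has its ring class field in $k$ is $\Z[\sqrt{-1}]$, and it occurs at two points of
$M^B$. So for large $p$ the set $M_0^B(p)(k)$ has four elements if $p\equiv1\bmod4$, and
is empty otherwise.

\begin{cor}
Let $k$ be a number field.

(1) Let $A$ be a QM-abelian surface over $k$ without CM, and let $p\notin\cN(k)$,
$p\nmid d$. Then the representation $\Gal(\Qb/k)\to\mathrm{GL}_2(\F_p)$ attached to $A[p]$
is irreducible.

(2) Only finitely many quaternion algebras occur as $\End_k(A)\otimes\Q$ for a
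geometrically simple abelian surface $A$ over $k$.
\end{cor}

\begin{proof}
A stable line in (1) gives a non-CM point of $M_0^B(p)(k)$. In (2), the algebra is an
indefinite division algebra $B$, and $A$ is $k$-isogenous to a surface on which a maximal
order acts. This gives a non-CM point of $M^B(k)$.
\end{proof}

\end{document}
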